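\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\aaa}{\mathcal{A}}
\newcommand{\ff}{\mathcal{F}}
\newcommand{\qq}{\mathcal{Q}}
\newcommand{\pp}{\mathcal{P}}
\newcommand{\dd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\RE}{{}^{E}\!R}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{hyp}[prop]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem*{exe}{Example}

\title[Classification of variational operators]{Classification of the variational operators of the Hamilton--Jacobi equation}
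\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A variational operator solves the evolutionary Hamilton--Jacobi equation by choosing a branch of the wavefront, monotonically with respect to the initial condition. We determine all the variational operators that are compatible with separation of variables, with no convexity assumption on the Hamiltonian. They are indexed by the prime fields of stable homotopy theory: there are the minmax operators of Chaperon and Sikorav with coefficients in $\QQ$ or $\FF_\ell$, one further operator for each Morava $K$-theory, and nothing else. The proof combines a doubling of variables with the nilpotence theorem of Devinatz, Hopkins and Smith. We also show that, when separation of variables is not required, a nondegenerate quadratic Hamiltonian has a unique variational operator if and only if it is convex, concave or two-dimensional.
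\end{abstract}

\maketitle

\section{Introduction}

This article is about the generalized solutions of the evolutionary Hamilton--Jacobi equation
\begin{equation}\tag{HJ}\label{HJ}
\dd_t u(t,q)+H(t,q,\dd_q u(t,q))=0,\qquad q\in\rr^d,
\end{equation}
for a Lipschitz initial condition and a Hamiltonian on which no convexity is assumed.

The characteristics of \eqref{HJ} sweep out a multivalued solution, the \emph{wavefront} (see \S\ref{introchar}). There are two established ways of obtaining a single-valued one. The first is the viscosity solution of Crandall and Lions \cite{CL}. Roos \cite{Roos} proved that for every Hamiltonian $H(p)$ with bounded second derivative that is neither convex nor concave, the viscosity solution leaves the wavefront for some smooth initial condition. For solutions carried by characteristics one has to turn to the second way, the \emph{variational solutions} of Chaperon and Sikorav, which pick a branch of the wavefront by a minmax \cite{Cha91,Vit96}. They remain available in nonconvex problems where viscosity solutions may fail, such as multi-time equations \cite{CV} and homogenization in general ergodic media \cite{Vit21}.

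Viscosity solutions rest on a uniqueness theorem, whereas variational solutions rest on a construction. A wavefront can have many continuous sections. To single one out, Roos \cite{Roos19,Roos} asks that the solution depend monotonically on the initial condition, which leads to the notion of \emph{variational operator} (see \S\ref{introvar}). Following Bernard \cite{Ber}, she shows that this determines the solution for semiconcave data and short times. This leaves the general uniqueness problem: what are all the variational operators, and is the minmax the only mechanism that produces them?

We solve this problem under one more requirement, which classical and viscosity solutions both meet: two uncoupled equations may be solved separately. A family of variational operators with this property is called \emph{separable}. The answer involves the \emph{prime homology theories} (see \S\ref{introprime}): rational homology, homology modulo a prime $\ell$, and the Morava $K$-theories $K(\ell,n)$.

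\begin{theo}\label{main}
For each prime homology theory $E$, the minmax in $E$ defines a separable family $\RE$ of variational operators, and $\RE^t_{s,H}u(q)$ is continuous in $(s,t)$.

Conversely, let $R$ be any separable family of variational operators. For all $s<t$ there is a unique prime homology theory $E$ such that
\[R^t_{s,H}=\RE^t_{s,H}\quad\text{for every Hamiltonian $H$, in every dimension.}\]
If $R^t_{s,H}u(q)$ is always continuous in $(s,t)$, then $E$ does not depend on $(s,t)$.
\end{theo}

No topology appears in the assumptions of the converse. It applies to any construction of variational solutions that has the required properties, whatever its method. For ordinary homology, $\RE$ is the operator of Chaperon and Sikorav. To our knowledge the operators given by Morava $K$-theories are new. All these families are distinct, and those given by $\QQ$ and the fields $\FF_\ell$ already differ for $H=p_1^2+p_2^2-p_3^2-p_4^2$.

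Separability cannot be dropped: this last Hamiltonian has uncountably many variational operators (Remark \ref{many}). We do not classify the operators of a single Hamiltonian, but we find exactly when they are unique in the quadratic case.

\begin{theo}\label{quad}
Let $H(p)$ be a nondegenerate quadratic form on $\rr^d$. It has exactly one variational operator if and only if it is convex, or concave, or $d=2$.
\end{theo}

In particular, for the saddle Hamiltonian $p_1p_2$ studied in \cite{Roos}, uniqueness holds for all Lipschitz data and all times.

Let us describe the closest earlier work. The minmax of generating families and its additivity under direct sums go back to Viterbo \cite{Vit92}. Joukovskaia \cite{Jou} identified the resulting solution with the Lax--Oleinik semigroup in the convex case. Wei \cite{Wei} showed, with an example of Laudenbach, that the minmax of a function can depend on the coefficient field. For Hamiltonian spectral invariants, Humili\`ere, Le Roux and Seyfaddini \cite{HLS} proved an axiomatic uniqueness theorem for autonomous systems on aspherical surfaces. Morava $K$-theories were used in Floer theory by Abouzaid and Blumberg \cite{AB}. That they are the prime fields of stable homotopy theory, and that nilpotence leads to classification theorems, is due to Hopkins and Smith \cite{HS}; see also \cite{Bal}. The study of all monotone and multiplicative functionals is in the spirit of Strassen's asymptotic spectrum \cite{Str}. What we add is that the axioms of a variational operator, together with separability, force it to be homological. The main tool for this is a doubling of variables, adapted from the theory of viscosity solutions.

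Throughout, a Hamiltonian is a function satisfying the assumption of \cite{Roos}.

\begin{hyp}\label{hyp}
The function $H:\rr\times T^\star\rr^d\to\rr$ is $\cc^2$, and for some $C>0$,
\[\|\dd^2_{(q,p)}H(t,q,p)\|\le C,\qquad |\dd_{(q,p)}H(t,q,p)|\le C(1+|p|).\]
\end{hyp}

\subsection{Characteristics and wavefront}\label{introchar}
A \emph{trajectory} is a solution $\gamma=(q,p)$ of $\dot q=\dd_pH$, $\dot p=-\dd_qH$. We write $\phi^t_s$ for the flow and $\aaa^t_s(\gamma)=\int_s^t(p\cdot\dot q-H)\,d\tau$ for the action. If $u$ is a $\cc^1$ initial condition at time $s$, the fibre of the wavefront above $(t,q)$ is
\[\ff^t_su(q)=\left\{u(x)+\aaa^t_s(\gamma)\ \middle|\ \gamma\text{ is a trajectory},\ \gamma(s)=(x,du(x)),\ \gamma(t)\in T^\star_q\rr^d\right\}.\]

\begin{exe}
Fix $s<t$. To a nondegenerate quadratic form $Z(x)=\frac12Ax\cdot x$ associate the Hamiltonian
\begin{equation}\label{HZ}
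H_Z(p)=\frac{A^{-1}p\cdot p}{2(t-s)}.
\end{equation}
The trajectory starting from $(q+x,p)$ ends above $q$ if and only if $p=-Ax$, and its action is then $Z(x)$. Hence $\ff^t_su(q)$ is the set of critical values of $Z+u(q+\cdot)$.
\end{exe}

\subsection{Variational operators}\label{introvar}
Following \cite{Roos}, a \emph{variational operator} for $H$ is a family $(R^t_s)_{s\le t}$ of maps from the set of Lipschitz functions on $\rr^d$ to itself such that
\begin{enumerate}
\item $R^t_su\le R^t_sv$ whenever $u\le v$,
\item $R^t_s(u+c)=R^t_su+c$ for all constants $c$,
\item $R^t_su(q)\in\ff^t_su(q)$ for all $q$ whenever $u$ is $\cc^1$.
\end{enumerate}
We write $(u\oplus u')(q,q')=u(q)+u'(q')$, and likewise $H\oplus H'$ for Hamiltonians.

\begin{defi}
A \emph{separable family} is the choice of a variational operator $R^t_{s,H}$ for every Hamiltonian $H$ in every dimension $d\ge1$, in such a way that
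\[R^t_{s,H\oplus H'}(u\oplus u')=R^t_{s,H}u\oplus R^t_{s,H'}u'.\]
\end{defi}

No regularity with respect to $H$ is assumed.

\subsection{Prime homology theories}\label{introprime}
For a prime number $\ell$ and $1\le n<\infty$, the Morava $K$-theory $K(\ell,n)$ is a multiplicative generalized homology theory with coefficient ring $\FF_\ell[v,v^{-1}]$, where $v$ has degree $2(\ell^n-1)$. We let $K(\ell,\infty)$ be homology with coefficients in $\FF_\ell$. The countable set $\pp$ of \emph{prime homology theories} consists of all the $K(\ell,n)$, $1\le n\le\infty$, and of rational homology. We also denote the ordinary theories by $\FF_\ell$ and $\QQ$.

A stable homotopy class $\theta\in\pi^s_k(T)$ of a pointed CW complex has a Hurewicz image $[\theta]_E\in\tilde E_k(T)$. We quote three results, for which \cite{Rav} is a general reference.

\begin{prop}\label{quoted}
\begin{enumerate}
\item \emph{K\"unneth formula} \cite[\S1]{HS}. For $E\in\pp$, the coefficient ring $E_*$ is a graded field and $\tilde E_*(T\wedge T')\cong\tilde E_*(T)\otimes_{E_*}\tilde E_*(T')$. In particular $[\theta\wedge\theta']_E\ne0$ if and only if $[\theta]_E\neq0$ and $[\theta']_E\neq0$.
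\item \emph{Nilpotence theorem} \cite{DHS}, \cite[Theorem 3]{HS}. If $[\theta]_E=0$ for all $E\in\pp$, then $\theta^{\wedge m}=0$ in $\pi^s_{mk}(T^{\wedge m})$ for some $m$.
\item \emph{Existence of finite complexes of every type} \cite{Mit}, \cite{Rav}. For each $\ell$ and $1\le n<\infty$, there is a finite complex whose reduced $K(\ell,m)$-homology vanishes for $m=n$ and does not vanish for $n<m\le\infty$.
\end{enumerate}
\end{prop}

In \cite{HS}, statement (2) is given after localization at a prime. Our form follows, because $[\theta]_\QQ=0$ makes $\theta$ a torsion class, so that only finitely many primes have to be considered.

\subsection{Minmax selectors}\label{introsel}
Let $\qq$ be the set of functions $f=Z+h$ on some $\rr^N$, $N\ge1$, where $Z$ is a nondegenerate quadratic form and $h$ is Lipschitz. We call $Z$ the \emph{quadratic part} of $f$, and write $f^c=\{f<c\}$.

\begin{defi}
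A \emph{selector} is a map $\sigma:\qq\to\rr$ such that
\begin{itemize}
\item[(S1)] $\sigma(f)\le\sigma(g)$ if $f\le g$ and $f,g$ have the same quadratic part,
\item[(S2)] $\sigma(f)$ is a critical value of $f$ if $f$ is $\cc^1$,
\item[(S3)] $\sigma(f\oplus g)=\sigma(f)+\sigma(g)$.
\end{itemize}
A \emph{weak selector for $Z$} is a map defined only on the functions with quadratic part $Z$, which satisfies (S1) and (S2) and commutes with the addition of constants.
\end{defi}

A weak selector is $1$-Lipschitz for the uniform norm.

For an open set $U\subset\rr^N$, let $T(U)$ be the mapping cone of the inclusion $U\subset\rr^N$, so that $\tilde E_*(T(U))=E_*(\rr^N,U)$. Given $f=Z+h$, choose a $Z$-orthogonal splitting $\rr^N=V_+\oplus V_-$ with $Z$ positive on $V_+$ and negative on $V_-$. We write $x=x_++x_-$ and $k=\dim V_-$. Since $f$ tends to $-\infty$ at infinity in $V_-$, a large disc $D\subset V_-$ gives a map $(D,\dd D)\to(\rr^N,f^c)$, and hence a class
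\[\theta_f(c)\in\pi^s_k(T(f^c)).\]
For $E\in\pp$, the \emph{minmax of $f$ in $E$} is
\[\sigma_E(f)=\inf\left\{c\in\rr\ \middle|\ [\theta_f(c)]_E=0\right\}.\]
When $k\ge1$, it is the level at which the sphere $\dd D$ becomes an $E$-boundary in $f^c$.

\begin{prop}\label{issel}
For each $E\in\pp$, $\sigma_E$ is a selector. It does not depend on the splitting, and it is invariant under affine changes of variables.
\end{prop}

\begin{prop}\label{distinct}
The selectors $\sigma_E$, $E\in\pp$, are pairwise distinct. Those given by $\QQ$ and the fields $\FF_\ell$ already differ on functions whose quadratic part has signature $(2,2)$.
\end{prop}

Section \ref{finite} classifies the selectors, and is the core of the article. Section \ref{gen} builds the operators $\RE$. Section \ref{saddle} contains the examples that prove Proposition \ref{distinct} and Theorem \ref{quad}. In Section \ref{proofmain} we show that a separable family is determined by its values on quadratic Hamiltonians, and deduce Theorem \ref{main}. Section \ref{minmax} proves Proposition \ref{issel} and does not depend on the others.

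\section{Finite-dimensional version of Theorem \ref{main}}\label{finite}

\begin{theo}\label{selectors}
Every selector is equal to $\sigma_E$ for some $E\in\pp$.
\end{theo}

The plan is the following. We first show that a selector is odd, so that it is enough to find $E$ with $\sigma\le\sigma_E$. We then show that the classes $\theta_f(c)$ with $c<\sigma(f)$ have nonzero smash products. The nilpotence theorem provides a theory that detects any finite number of them, and a compactness argument provides one that detects them all.

\begin{lem}[Doubling of variables]\label{double}
Let $\sigma$ be a selector. Then $\sigma(-f)=-\sigma(f)$ for all $f\in\qq$. Moreover, for each $Z$ and $L$ there is $\rho>0$ such that
\begin{equation}\label{local}
\sigma(f)-\sigma(g)\le\max_{|x|\le\rho}\,(f-g)\qquad\text{whenever $f-Z$ and $g-Z$ are $L$-Lipschitz.}
\end{equation}
In particular $\sigma$ restricts to a weak selector for each $Z$.
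\end{lem}

\begin{proof}
Write $Z(x)=\frac12Ax\cdot x$, take $\rho=3L\|A^{-1}\|+2$, and let $m$ be the maximum in \eqref{local}. Let $\psi(z)=L\sqrt{|z|^2+\ep^2}$. Choose a smooth function $\chi\ge2L(|x|-\rho)_+$ with $|\nabla\chi|\le2L$ that vanishes for $|x|\le\rho-1$. Then
\[f(x)-g(y)\le Z(x)-Z(y)+\psi(x-y)+\chi(x)+m.\]
At a critical point of the right-hand side,
\[Ax+\nabla\psi(x-y)+\nabla\chi(x)=0,\qquad Ay+\nabla\psi(x-y)=0.\]
The first equation gives $|x|<\rho-1$, so $\chi$ vanishes near $x$, and then $x=y$. The only critical value is thus $m+L\ep$. By (S1)--(S3), and letting $\ep\to0$, we get $\sigma(f)+\sigma(-g)\le m$. In particular $\sigma(f)+\sigma(-f)\le0$. In the same way, the minorant $Z(x)-Z(y)-\psi(x-y)$ of $f(x)-f(y)$ gives $\sigma(f)+\sigma(-f)\ge0$. Both statements follow.
\end{proof}

The next two lemmas bound a selector by the maximum of $f$ on a deformed copy of $V_-$. The first one does not use (S3).

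\begin{lem}\label{isotopy}
Let $\tau$ be a weak selector for $Z$, let $f=Z+h$ be smooth, and let $(\Phi_\mu)_{\mu\in[0,1]}$ be a compactly supported isotopy of $\rr^N$ starting from the identity. Then $\tau(f)\le\sup_{V_-}f\circ\Phi_1$.
\end{lem}

\begin{proof}
The function $\mu\mapsto\tau(f\circ\Phi_\mu)$ is continuous and takes its values among the critical values of $f$. By Sard's theorem it is constant, so we may assume that $\Phi_1$ is the identity. If $h$ is $L$-Lipschitz,
\[f(x)\le f(x_-)+Z(x_+)+L\sqrt{|x_+|^2+\ep^2}.\]
The critical points of the right-hand side lie in $V_-$. Hence $\tau(f)\le\sup_{V_-}f+L\ep$.
\end{proof}

We call a continuous map $\varphi:V_-\to\rr^N$ \emph{standard at infinity} if it equals the inclusion outside a compact set.

\begin{lem}\label{disc}
Let $\sigma$ be a selector, $f\in\qq$ a smooth function and $\varphi$ a map that is standard at infinity. Then $\sigma(f)\le\sup f\circ\varphi$.
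\end{lem}

\begin{proof}
By approximation we may assume that $\varphi(z)=z+\delta(z)$ with $\delta$ smooth and compactly supported. Choose a smooth compactly supported $\beta\ge0$ on $V_-\cong\rr^k$ that is positive on the support of $\delta$, and set $e(z)=\ep(\beta(z),\beta(z)z)\in\rr^{1+k}$. Consider the two successive paths of maps from $V_-$ to $\rr^N\times\rr^{1+k}$
\[z\mapsto(z,\mu e(z))\qquad\text{and}\qquad z\mapsto(z+\mu\delta(z),e(z)),\qquad \mu\in[0,1].\]
All these maps are proper embeddings. This is clear for the first path. For the second, $z$ is a smooth function of $e(z)$ where $\beta(z)>0$. A point where $\beta(z)=0$ is sent to $(z,0)$, and $\delta$ vanishes near it.

The embeddings do not move outside a compact set, so they are induced by a compactly supported isotopy of the ambient space \cite[Chapter 8]{Hir}. Apply Lemma \ref{isotopy} to $f\oplus|w|^2$, where $w\in\rr^{1+k}$. This gives
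\[\sigma(f)=\sigma(f\oplus|w|^2)\le\sup\left(f\circ\varphi+|e|^2\right),\]
and we let $\ep\to0$.
\end{proof}

We recall a standard description of smash products. For open sets $U\subset\rr^N$ and $U'\subset\rr^{N'}$, put $U\star U'=(U\times\rr^{N'})\cup(\rr^N\times U')$. This set is a homotopy pushout of the two projections of $U\times U'$, so it is naturally homotopy equivalent to the join of $U$ and $U'$. Since $T(U)$ is homotopy equivalent to the unreduced suspension of $U$, we have
\begin{equation}\label{join}
T(U\star U')\simeq T(U)\wedge T(U'),\qquad U\star\{y\in\rr^j:|y|>1\}\simeq\Sigma^{j-1}T(U).
\end{equation}
Under the first equivalence, a product of discs represents the smash product of their classes. Under the second, the boundary of the product of a disc $D$ with a large disc of $\rr^j$ represents the $(j-1)$-fold suspension of the class of $D$.

\begin{prop}\label{products}
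Let $\sigma$ be a selector. Let $f_1,\dots,f_r\in\qq$ be smooth, and let $c_i<\sigma(f_i)$ be a regular value of $f_i$. Then the stable class $\theta_{f_1}(c_1)\wedge\dots\wedge\theta_{f_r}(c_r)$ is nonzero.
\end{prop}

\begin{proof}
Let $U=f_1^{c_1}\star\dots\star f_r^{c_r}\subset\rr^N$. It is the set of points $(x_1,\dots,x_r)$ such that $f_i(x_i)<c_i$ for at least one $i$. Let $V_-$ be the product of the negative spaces, and let $D\subset V_-$ be a product of large discs. The class in the statement is represented by $(D,\dd D)\to(\rr^N,U)$.

Suppose that it vanishes. Then its $(j-1)$-fold suspension is null-homotopic for some $j\ge2$. Append to the list the function $f_{r+1}(y)=-|y|^2$ on $\rr^j$, with $c_{r+1}=-1<0=\sigma(f_{r+1})$. By \eqref{join}, for this longer list the sphere $\dd D$ is contractible in $U$. We may therefore assume that this holds for the original list. We also take $D$ so large that $\bigoplus f_i<c:=\sum c_i$ on $V_-$ outside the interior of $D$.

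There is then a map $\varphi:V_-\to U$ that equals the inclusion outside $D$. Since $\varphi(D)$ is a compact subset of $U$, there are smooth functions $g_i\ge0$, with compact support in $f_i^{c_i}$, such that $\bigoplus g_i>0$ on $\varphi(D)$. For $\lambda$ large, $\bigoplus(f_i-\lambda g_i)<c$ on all of $\varphi(V_-)$. Lemma \ref{disc} and (S3) give
\begin{equation}\label{toolow}
\sum_i\sigma(f_i-\lambda g_i)\le\sum_ic_i.
\end{equation}

On the other hand, $c_i$ is a regular value of $f_i-\lambda g_i$ for every $\lambda\ge0$. Indeed this function is less than $c_i$ on the support of $g_i$, and equals $f_i$ elsewhere. The continuous function $\lambda\mapsto\sigma(f_i-\lambda g_i)$ therefore never takes the value $c_i$. It is larger than $c_i$ at $\lambda=0$, hence for all $\lambda\ge0$. This contradicts \eqref{toolow}.
\end{proof}

\begin{lem}\label{open}
Let $\theta\in\pi^s_k(T)$.
\begin{enumerate}
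\item If $[\theta]_\QQ=0$, then for all but finitely many $\ell$, $[\theta]_{K(\ell,n)}=0$ for every $n\le\infty$.
\item If $[\theta]_{\FF_\ell}=0$, then $[\theta]_{K(\ell,n)}=0$ for all but finitely many $n$.
\end{enumerate}
\end{lem}

\begin{proof}
In the first case $\theta$ has finite order. The $K(\ell,n)$-homology groups are $\FF_\ell$-vector spaces, so the claim holds when $\ell$ does not divide this order.

In the second case $\theta$ comes from a finite subcomplex $T'$ in which its image in mod $\ell$ homology already vanishes. Suppose $2(\ell^n-1)>\max(k,\dim T')$. Then the Atiyah--Hirzebruch spectral sequences of $S^k$ and $T'$ have no differentials, and have a single term in total degree $k$. They identify reduced $K(\ell,n)$-homology in degree $k$ with reduced mod $\ell$ homology, compatibly with $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{selectors}]
For $f\in\qq$ smooth and $c<\sigma(f)$ a regular value, set
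\[\pp(f,c)=\{E\in\pp\mid[\theta_f(c)]_E\ne0\}.\]
Any finite number of these sets have a common element. Indeed, let $\theta$ be the smash product of the corresponding classes. Proposition \ref{products}, applied to lists with repetitions, shows that no smash power of $\theta$ vanishes. By the nilpotence theorem $[\theta]_E\neq0$ for some $E$, and this $E$ detects each factor.

Suppose that the intersection of all the sets $\pp(f,c)$ is empty. One of them omits $\QQ$, and by Lemma \ref{open} it involves only finitely many primes $\ell$. For each of these primes, one of the sets omits $\FF_\ell$, and so contains only finitely many of the $K(\ell,n)$. The sets chosen so far have a finite intersection, each element of which is omitted by one more set. We obtain finitely many sets with no common element, a contradiction.

Hence some $E$ belongs to every $\pp(f,c)$. For this $E$ we have $\sigma_E(f)\ge c$ whenever $f$ is smooth and $c<\sigma(f)$ is a regular value. By Sard's theorem and uniform approximation, $\sigma_E\ge\sigma$ on $\qq$. Both selectors are odd by Lemma \ref{double}, so they are equal.
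\end{proof}

\section{Generating families and the operators $\RE$}\label{gen}

We use Chaperon's broken trajectories \cite{Cha84}, with a truncation in the momentum similar to that of \cite{Roos19}. We give the details because Section \ref{proofmain} needs some freedom in the truncation.

Fix $H$ and a constant $C$ as in Hypothesis \ref{hyp}. If $0\le t-s\le\frac1{4C}$, then $\phi^t_s-\mathrm{id}$ is $\frac12$-Lipschitz. Given $(y,p)$, there is thus a unique $x$ such that the trajectory $\gamma$ starting from $(x,p)$ ends at some point $(y,p')$ above $y$. Set
\[F^t_s(y,p)=\aaa^t_s(\gamma)-p\cdot(y-x).\]
This function is continuous in all its arguments. From $d\aaa^t_s=p'\,dy-p\,dx$ we get
\begin{equation}\label{dF}
\dd_yF^t_s=p'-p,\qquad\dd_pF^t_s=x-y.
\end{equation}
By Gronwall's lemma, both derivatives are bounded by $2C(t-s)(1+|p|)$.

For general $s\le t$, take a subdivision $s=t_0\le\dots\le t_n=t$ with steps at most $\frac1{4C}$. Write $F_i=F^{t_{i+1}}_{t_i}$ and $c_i=2C(t_{i+1}-t_i)\le\frac12$.

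\begin{defi}
A \emph{truncation at level $\Lambda$} is a family $G=(G_i)_{0\le i<n}$ of $\cc^1$ Lipschitz functions of $(y,p)$ such that $G_i=F_i$ for $|p|\le\Lambda$, and $|\dd_yG_i|\le c_i(1+|p|)$ everywhere.
\end{defi}

An example is the \emph{standard truncation} $G_i(y,p)=F_i(y,\pi(p))$. Here $\pi$ is a smooth bounded Lipschitz map with $|\pi(p)|\le|p|$, equal to the identity for $|p|\le\Lambda$. Given a truncation, define
\[W^G(q_0,p_0,\dots,q_{n-1},p_{n-1},q_n)=\sum_{i=0}^{n-1}p_i\cdot(q_{i+1}-q_i)+G_i(q_{i+1},p_i).\]
We have $\dd_{q_0}W^G=-p_0$, and we set $p_n=\dd_{q_n}W^G$. If $\zeta+a$ denotes the point obtained from $\zeta$ by adding $a\in\rr^d$ to all the positions $q_0,\dots,q_n$, then
\begin{equation}\label{transl}
|W^G(\zeta+a)-W^G(\zeta)|\le M_G|a|,\qquad M_G=\sum_i\sup|\dd_yG_i|.
\end{equation}

\begin{lem}\label{broken}
Let $G$ be a truncation at level $\Lambda(L):=e^{4C(t-s)}(1+L)$. Consider a point at which $W^G$ is critical with respect to all variables other than $q_0$ and $q_n$. If $|p_0|\le L$ or $|p_n|\le L$, then the $(q_i,p_i)$ are the values at the times $t_i$ of a trajectory $\gamma$, and $W^G=\aaa^t_s(\gamma)$.
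\end{lem}

\begin{proof}
The equations are $q_i=q_{i+1}+\dd_pG_i(q_{i+1},p_i)$ and $p_{i+1}=p_i+\dd_yG_i(q_{i+1},p_i)$. By the second one, the ratio $(1+|p_{i+1}|)/(1+|p_i|)$ lies in $[1-c_i,1+c_i]\subset[e^{-2c_i},e^{2c_i}]$. So $|p_i|<\Lamb\allowbreak da(L)$ for all $i$, we may replace $G_i$ by $F_i$, and \eqref{dF} concludes.
\end{proof}

Let $u$ be $L$-Lipschitz and let $G$ be a truncation at level $\Lambda(L)$. The function
\[S^G_{u,q}(\xi)=u(q_0)+W^G(\xi,q),\qquad\xi=(q_0,p_0,\dots,q_{n-1},p_{n-1}),\]
belongs to $\qq$. Its quadratic part is $\sum p_i\cdot(q_{i+1}-q_i)$ with $q_n$ replaced by $0$. If $u$ is $\cc^1$, its critical values lie in $\ff^t_su(q)$ by Lemma \ref{broken}.

\begin{prop}\label{exist}
For $E\in\pp$, the number $\RE^t_{s,H}u(q):=\sigma_E(S^G_{u,q})$ does not depend on the choices made. It is continuous in $(s,t)$, and $\RE$ is a separable family of variational operators.
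\end{prop}

\begin{proof}
By \eqref{transl} and the invariance of $\sigma_E$ under translations, $\sigma_E(S^G_{u,q})$ is $(L+M_G)$-Lipschitz in $q$. It is also continuous in $u$ for the uniform norm. It is therefore enough to prove the independence for smooth $u$ and almost every $q$.

By Sard's theorem, almost every $q$ is a regular value of the $\cc^1$ map from $\rr^d$ to $\rr^d$ that sends $x$ to the position of $\phi^t_s(x,du(x))$. For such $q$, the set $\ff^t_su(q)$ is countable. Consider a path of $\cc^1$ functions $Z+h_\mu$ whose critical values lie in this set, where $h_\mu$ is equi-Lipschitz and continuous in $\mu$ for locally uniform convergence. By \eqref{local}, $\sigma_E$ is continuous along the path, hence constant. We apply this three times.
\begin{itemize}
\item Two truncations for the same subdivision are joined by a segment of truncations.
\item Two subdivisions with the same number of steps are joined by a segment of subdivisions, along which we use standard truncations.
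\item Suppose $n\geq2$ and $t_0=t_1$, so that $G_0=0$ for the standard truncation. In the variable $z=q_1-q_0$, the function $S^G_{u,q}$ reads $u(q_1-z)+p_0\cdot z+W'$, where $W'$ is associated with the subdivision $t_1,\dots,t_n$. Replace $u(q_1-z)$ by $u(q_1-\mu z)$. Critical points satisfy $z=0$, so the critical values do not depend on $\mu$. At $\mu=0$, (S3) removes the term $p_0\cdot z$.
\end{itemize}
These moves connect all choices for a given $C$. A standard truncation at a high level, for a fine subdivision, is allowed for two given values of $C$ at once. The independence follows.

The three properties of a variational operator now follow from (S1), (S2) and Lemma \ref{double}, using a common truncation. Continuity in $(s,t)$ follows from \eqref{local}, using regular subdivisions and standard truncations.

Finally, let $G$ and $G'$ be truncations at a high level for $H$ and $H'$, with the same constant $C$ and the same fine subdivision. Then $(G_i\oplus G_i')$ is a truncation for $H\oplus H'$ with constant $2C$. Up to the order of the variables, the associated function is $S^G_{u,q}\oplus S^{G'}_{u',q'}$. Separability follows from (S3).
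\end{proof}

\section{Examples for saddle Hamiltonians: proofs of Proposition \ref{distinct} and Theorem \ref{quad}}\label{saddle}

All our examples come from the following lemma. We take Euclidean coordinates in which $Z=|x_+|^2-|x_-|^2$, assume $k\ge2$, and let $S$ be the unit sphere of $V_-$.

\begin{lem}\label{realize}
Let $Y\subset\rr^N$ be a compact absolute neighbourhood retract with $Y\cap\{Z\le-1\}=S$. There is a smooth function $f$ with quadratic part $Z$ such that:
\begin{enumerate}
\item for $E\in\pp$, $\sigma_E(f)<0$ if and only if $S\to Y$ is zero in reduced $E$-homology,
\item if some map that is standard at infinity takes its values in $f^0$, then $S$ is contractible in $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Define $r$ as the identity on $Y$ and as $x_-/|x_-|$ on $\{Z\le-1\}$. This continuous map with values in $Y$ extends to an open neighbourhood $O$ of the closed set $Y\cup\{Z\le-1\}$. Take a smooth $g\ge0$ with compact support in $O$ such that $g>Z+1$ on $Y$, and set $f=Z+1-g$.

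We have $f^0\subset O$, and $r$ sends a large sphere $\dd D\subset V_-$ homeomorphically onto $S$. This proves (2) and the direct implication in (1). Conversely, on the closed set $Y\cup\{x\in V_-:|x|\ge1\}$ the function $f$ is negative and tends to $-\infty$ at infinity. So this set lies in $f^c$ for some $c<0$. In this set $\dd D$ is homotopic to $S$, which gives the other implication.
\end{proof}

\begin{proof}[Proof of Proposition \ref{distinct}]
Let $X$ be a finite polyhedron embedded in the unit sphere of $V_+$, and let $\eta:S\to X$ be continuous. The set
\[Y=X\cup\{\mu\,\eta(\omega)+(1-\mu)\,\omega\mid\omega\in S,\ \mu\in[0,1]\}\]
is a copy of the mapping cylinder of $\eta$. On it $Z=2\mu-1$, so Lemma \ref{realize} applies. We get a function $f$ such that $\sigma_E(f)<0$ exactly when $\eta$ is zero in reduced $E$-homology. It remains to separate two given theories by such a map.

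Take $V_+=V_-=\mathbb{C}$ and $\eta(\omega)=\omega^\ell$ on the unit circle. This map vanishes exactly in the theories $K(\ell,n)$ associated with the prime $\ell$. This proves the second statement, and separates all theories of different characteristics.

Now let $n<m\le\infty$. Let $X_0$ be given by Proposition \ref{quoted}(3), and let $X_0^\vee$ be its Spanier--Whitehead dual. Consider the coevaluation $S^0\to X_0\wedge X_0^\vee$. It vanishes in $K(\ell,n)$-homology, because its target is acyclic. It does not vanish in $K(\ell,m)$-homology, because the identity of $X_0$ factors through its smash product with $X_0$. After enough suspensions it is represented by a map $\eta$ from a sphere to a finite polyhedron, which we embed in a sphere of large dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quad}]
Fix $s<t$ and write $H=H_Z$ as in \eqref{HZ}. A variational operator and a point $q$ give the weak selector $Z+u(q+\cdot)\mapsto R^t_su(q)$. Conversely, a weak selector $\tau$ gives the operator $R^t_su(q)=\tau(Z+u(q+\cdot))$, and this function of $q$ has the Lipschitz constant of $u$. So we must decide when $\sigma_\QQ$ is the only weak selector for $Z$. Note that $f\mapsto-\tau(-f)$ is a weak selector for $-Z$, and that $\sigma_\QQ$ is odd.

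Suppose that $Z$ is definite or that $d=2$. Let $f$ be smooth and $c>\sigma_\QQ(f)$. We claim that a compactly supported isotopy sends $V_-$ into $f^c$. If $k=0$, the vanishing of $[\theta_f(c)]_\QQ$ means that $f^c$ is nonempty. If $k=d$, it means that $f^c=\rr^d$. If $k=1$ and $d=2$, it means that the two ends of $V_-$ lie in the same component of $f^c$. This open set then contains a smoothly embedded line that coincides with $V_-$ outside a compact set, and the claim follows from the Schoenflies theorem. By Lemma \ref{isotopy} and approximation, $\tau\le\sigma_\QQ$ for every weak selector $\tau$. The same result for $-Z$ gives $\tau\ge\sigma_\QQ$.

Suppose now that $Z$ is indefinite and $d\ge3$. Replacing $Z$ by $-Z$ if necessary, we have $2\le k<d$. Define
\[\tau(f)=\inf\{\sup f\circ\varphi\mid\varphi\text{ standard at infinity}\}.\]
This number is finite, since the image of each $\varphi$ meets $V_+$ by a degree argument. It is monotone and commutes with constants. It satisfies (S2) by the deformation lemma recalled in Section \ref{minmax}. So $\tau$ is a weak selector.

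Let $Y$ be obtained from the unit disc of $V_-$ by removing two small interior discs and joining their boundaries by a tube in $V_-\oplus\rr\subset\rr^d$, inside the region $|x_-|<1$. Then $Y$ is $S^1\times S^{k-1}$ minus an open disc, and its boundary $S$ is zero in rational homology. But $S$ is not contractible in $Y\simeq S^1\vee S^{k-1}$. Otherwise $S^1\times S^{k-1}$ would be homotopy equivalent to a wedge of spheres, which its cup product forbids. Lemma \ref{realize} gives a function with $\sigma_\QQ(f)<0\le\tau(f)$.
\end{proof}

\begin{rem}\label{many}
Let $Z$ have signature $(2,2)$. For each nonempty set $\mathcal L$ of primes, $\inf_{\ell\in\mathcal L}\sigma_{\FF_\ell}$ is a weak selector for $Z$, because the critical values of a $\cc^1$ function of $\qq$ form a compact set. On the function built from $\omega\mapsto\omega^\ell$, it is negative exactly when $\ell\in\mathcal L$. So $H_Z$ has uncountably many variational operators.
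\end{rem}

\section{Proof of Theorem \ref{main}}\label{proofmain}

It remains to pass from quadratic Hamiltonians to general ones. The operators of two Hamiltonians are related only through separability, so we couple the given equation with a quadratic one whose initial condition encodes the opposite of a generating family. A second doubling of variables shows that the two cancel.

Fix $s<t$, a Hamiltonian $H$ on $\rr^d$ and $q\in\rr^d$. Let $Z$ be a nondegenerate quadratic form on $\rr^N$, and let $w(x,\xi)$ be a $\cc^1$ initial condition for $H\oplus H_Z$. By the example of \S\ref{introchar}, the wavefront above $(t,q,0)$ consists of the numbers
\begin{equation}\label{front}
w(x,\xi)+Z(\xi)+\aaa^t_s(\gamma),
\end{equation}
where $\dd_\xi(w+Z)=0$ at $(x,\xi)$, and $\gamma$ is a trajectory of $H$ that starts from $(x,\dd_xw)$ and ends above $q$.

\begin{prop}\label{cancel}
Let $E\in\pp$, $\lambda\in\rr$, and let $u$ be Lipschitz on $\rr^d$. Assume that for each $Z$ there is a nondecreasing functional $\tau_Z$ on the Lipschitz functions on $\rr^d\times\rr^N$ such that $\tau_Z(w)$ is one of the numbers \eqref{front} when $w$ is $\cc^1$, and
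\[\tau_Z(u\oplus h)=\lambda+\sigma_E(Z+h)\qquad\text{for all Lipschitz }h.\]
Then $\lambda=\RE^t_{s,H}u(q)$.
\end{prop}

\begin{proof}
Let $L$ be a Lipschitz constant of $u$. Fix a subdivision and set $\Lambda=\Lambda(L)$. Take a truncation $G^0$ at level $\Lambda+1$, and set $M=M_{G^0}$. Then take a truncation $G^1$ at level $\max(\Lambda+1,\Lambda(L+M))$.

The differences $G^0_i-G^1_i$ are Lipschitz and vanish for $|p|\le\Lambda+1$. So there is a smooth Lipschitz function $b(p)$ that vanishes for $|p|\le\Lambda$ and satisfies $b\ge|G^0_i-G^1_i|$ for all $i$. The families $G^\pm_i=G^0_i\pm b(p)$ are truncations at level $\Lambda$, with
\[G^-_i\le G^1_i\le G^+_i,\qquad M_{G^\pm}=M.\]

Let $-Z$ be the common quadratic part of the functions $S^{G^\pm}_{u,q}$, and set
\[w^\pm(x,\xi)=u(x)-S^{G^\pm}_{u,q}(\xi)-Z(\xi).\]
Since $\sigma_E$ is odd, the assumption and Proposition \ref{exist} give
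\begin{equation}\label{defect}
\tau_Z(w^+)=\tau_Z(w^-)=\lambda-\RE^t_{s,H}u(q).
\end{equation}

We now translate the broken trajectory $(\xi,q)$ so that it starts at $x$. With $a=x-q_0$ and $\psi(a)=(L+M)\sqrt{|a|^2+\ep^2}$, define
\[\Psi^\pm(x,\xi)=\pm\psi(a)-W^{G^1}\big((\xi,q)+a\big).\]
The sum $\sum p_i\cdot(q_{i+1}-q_i)$ is unchanged by the translation, so the functions $\Psi^\pm-Z$ are Lipschitz in $(x,\xi)$. They are also $\cc^1$. By \eqref{transl} and the order between the truncations,
\begin{equation}\label{sandwich}
w^+\le\Psi^+-Z,\qquad w^-\ge\Psi^--Z.
\end{equation}

Let us compute the numbers \eqref{front} for $w=\Psi^\pm-Z$. Put $q_i'=q_i+a$, where $q_n=q$. For fixed $x$, the variables $(p_0,q'_1,\dots,p_{n-1},q'_n)$ are obtained from $\xi$ by an affine bijection, and
\[\Psi^\pm=\pm\psi(q'_n-q)-W^{G^1}(x,p_0,q'_1,\dots,p_{n-1},q'_n).\]
Suppose that $\dd_\xi\Psi^\pm=0$. Then $W^{G^1}$ is critical with respect to its intermediate variables, and $|p_n|=|\nabla\psi(q_n'-q)|\le L+M$. By Lemma \ref{broken}, the trajectory $\gamma$ starting from $(x,p_0)$ ends above $q'_n$, and its action equals $W^{G^1}$. Moreover $\dd_x\Psi^\pm=p_0$; this derivative is the same in both systems of variables, because $\dd_\xi\Psi^\pm=0$. So $\gamma$ is the trajectory that appears in \eqref{front}. As it ends above $q$, we have $q'_n=q$, and
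\[\Psi^\pm+\aaa^t_s(\gamma)=\pm\psi(0)=\pm(L+M)\ep.\]

Hence $\tau_Z(\Psi^\pm-Z)=\pm(L+M)\ep$. By \eqref{defect} and \eqref{sandwich}, $|\lambda-\RE^t_{s,H}u(q)|\le(L+M)\ep$ for all $\ep>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first statement is Proposition \ref{exist}. For the converse, let $R$ be a separable family and fix $s<t$. Define
\[\sigma(Z+h)=R^t_{s,H_Z}h(0).\]
Properties (S1) and (S2) follow from the definition of a variational operator and from the example of \S\ref{introchar}. Property (S3) follows from separability, since $H_{Z\oplus Z'}=H_Z\oplus H_{Z'}$. By Theorem \ref{selectors}, $\sigma=\sigma_E$ for some $E\in\pp$.

Given $H$, $u$ and $q$, the functionals $\tau_Z(w)=R^t_{s,H\oplus H_Z}w(q,0)$ satisfy the assumptions of Proposition \ref{cancel} with $\lambda=R^t_{s,H}u(q)$. Hence $R^t_{s,H}=\RE^t_{s,H}$ for all $H$.

To see that $E$ is unique, take any $E\in\pp$. Apply Proposition \ref{cancel} with $H=H_{Z'}$, $q=0$, $\tau_Z(w)=\sigma_E(Z'\oplus Z+w)$ and $\lambda=\sigma_E(Z'+u)$. We obtain
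\[\RE^t_{s,H_{Z'}}u(0)=\sigma_E(Z'+u).\]
By Proposition \ref{distinct}, different theories give different operators between the times $s$ and $t$.

Finally, assume that $R$ is continuous in $(s,t)$. For each $E$, the set of pairs $s<t$ at which $R$ and $\RE$ agree is closed in the half-plane $\{s<t\}$. These countably many sets form a partition of the half-plane. By Sierpi\'nski's theorem \cite[Theorem 6.1.27]{Eng}, a segment has no nontrivial countable partition into closed sets. So only one of them is nonempty.
\end{proof}

\begin{rem}
The converse uses separability only when one of the two Hamiltonians is a nondegenerate quadratic form. It therefore also holds for families defined only on the integrable Hamiltonians $H(p)$ with bounded second derivative.
\end{rem}

\section{Minmax arguments}\label{minmax}

This section proves Proposition \ref{issel}. The arguments are the classical ones for ordinary homology \cite{Vit92}; we check that they only need Proposition \ref{quoted}(1).

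If $f\in\qq$ is $\cc^1$, then $|\nabla f|$ tends to infinity at infinity, so the deformation lemma applies \cite[Theorem A.4]{Rab}. If $c$ is a regular value, it gives $\ep>0$ and a homotopy of $\rr^N$, starting from the identity and fixing $\{f\le c-1\}$ pointwise, whose final map sends $f^{c+\ep}$ into $f^{c-\ep}$.

\begin{lem}\label{low}
Let $f\in\qq$. For all sufficiently negative $a$, the set $f^a$ is contained in $\{x_-\ne0\}$, and the inclusion is a homotopy equivalence.
\end{lem}

\begin{proof}
Take coordinates in which $f=|x_+|^2-|x_-|^2+h$, with $h$ $L$-Lipschitz and $L\ge1$. Let $a$ be less than the infimum of $f$ on $\{|x_-|\le L\}$, which is finite. If $k=0$, both sets are empty. Otherwise, for each $x_+$ and each unit vector $\omega\in V_-$, the function $r\mapsto f(x_++r\omega)$ decreases strictly to $-\infty$ on $[L,\infty)$. Hence $f^a=\{x_++r\omega\mid r>\varrho(x_+,\omega)\}$ for a continuous positive function $\varrho$.
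\end{proof}

\begin{proof}[Proof of Proposition \ref{issel}]
Take $a$ as in Lemma \ref{low}. Then $E_*(\rr^N,f^a)$ is free of rank one over $E_*$, generated by $[\theta_f(a)]_E$. For $c\geq a$, the class $[\theta_f(c)]_E$ therefore vanishes if and only if the map $E_*(\rr^N,f^a)\to E_*(\rr^N,f^c)$ is zero. By the exact sequence of the triple, and because $E_*$ is a graded field, this is also equivalent to
\begin{equation}\label{lift}
E_*(f^c,f^a)\to E_*(\rr^N,\{x_-\neq0\})\quad\text{is nonzero.}
\end{equation}
The first criterion shows that $\sigma_E$ does not depend on the splitting and is invariant under affine changes of variables. It is finite, since $a\le\sigma_E(f)\le\sup_{V_-}f$.

If $f\le g$ have the same quadratic part, the inclusion $g^c\subset f^c$ sends $\theta_g(c)$ to $\theta_f(c)$. This gives (S1). If $c$ is a regular value of a $\cc^1$ function $f$, the deformation above sends $\theta_f(c+\ep)$ to $\theta_f(c-\ep)$, so $\sigma_E(f)\ne c$. This gives (S2).

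For (S3), let $F=f\oplus g$. If $c<\sigma_E(f)$ and $c'<\sigma_E(g)$, the inclusion $F^{c+c'}\subset f^c\star g^{c'}$ sends $\theta_F(c+c')$ to $\theta_f(c)\wedge\theta_g(c')$. This class is nonzero in $E$-homology by the K\"unneth formula, so $\sigma_E(F)\ge c+c'$.

If $c>\sigma_E(f)$ and $c'>\sigma_E(g)$, take $a$ very negative. Choose homogeneous classes $\alpha\in E_*(f^c,f^a)$ and $\beta\in E_*(g^{c'},g^a)$ with nonzero images under the maps \eqref{lift}. With $a'=a+\max(c,c')$, we have an inclusion of pairs
\[(f^c,f^a)\times(g^{c'},g^a)\subset(F^{c+c'},F^{a'}).\]
So $\alpha\times\beta$ defines a class in $E_*(F^{c+c'},F^{a'})$. Its image under the map \eqref{lift} for $F$ is the product of the images of $\alpha$ and $\beta$, which is nonzero. Hence $\sigma_E(F)\le c+c'$.
\end{proof}

\begin{thebibliography}{HLS16}

\bibitem[AB21]{AB}
M.~Abouzaid and A.~J. Blumberg.
\newblock Arnold conjecture and {M}orava {K}-theory.
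\newblock arXiv:2103.01507, 2021.

\bibitem[Bal10]{Bal}
P.~Balmer.
\newblock Spectra, spectra, spectra -- tensor triangular spectra versus {Z}ariski spectra of endomorphism rings.
\newblock {\em Algebr. Geom. Topol.}, 10:1521--1563, 2010.

\bibitem[Ber13]{Ber}
P.~Bernard.
\newblock Semi-concave singularities and the {H}amilton--{J}acobi equation.
\newblock {\em Regul. Chaotic Dyn.}, 18(6):674--685, 2013.

\bibitem[Cha84]{Cha84}
M.~Chaperon.
\newblock Une id\'ee du type ``g\'eod\'esiques bris\'ees'' pour les syst\`emes hamiltoniens.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 298:293--296, 1984.

\bibitem[Cha91]{Cha91}
M.~Chaperon.
\newblock Lois de conservation et g\'eom\'etrie symplectique.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 312:345--348, 1991.

\bibitem[CL83]{CL}
M.~G. Crandall and P.-L. Lions.
\newblock Viscosity solutions of {H}amilton--{J}acobi equations.
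\newblock {\em Trans. Amer. Math. Soc.}, 277(1):1--42, 1983.

\bibitem[CV08]{CV}
F.~Cardin and C.~Viterbo.
\newblock Commuting {H}amiltonians and {H}amilton--{J}acobi multi-time equations.
\newblock {\em Duke Math. J.}, 144(2):235--284, 2008.

\bibitem[DHS88]{DHS}
E.~S. Devinatz, M.~J. Hopkins, and J.~H. Smith.
\newblock Nilpotence and stable homotopy theory {I}.
\newblock {\em Ann. of Math. (2)}, 128:207--241, 1988.

\bibitem[Eng89]{Eng}
R.~Engelking.
\newblock {\em General Topology}.
\newblock Heldermann, Berlin, 1989.

\bibitem[Hir76]{Hir}
M.~W. Hirsch.
\newblock {\em Differential Topology}.
\newblock Springer, New York, 1976.

\bibitem[HLS16]{HLS}
V.~Humili\`ere, F.~Le~Roux, and S.~Seyfaddini.
\newblock Towards a dynamical interpretation of {H}amiltonian spectral invariants on surfaces.
\newblock {\em Geom. Topol.}, 20:2253--2334, 2016.

\bibitem[HS98]{HS}
M.~J. Hopkins and J.~H. Smith.
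\newblock Nilpotence and stable homotopy theory {II}.
\newblock {\em Ann. of Math. (2)}, 148:1--49, 1998.

\bibitem[Jou91]{Jou}
T.~Joukovskaia.
\newblock {\em Singularit\'es de minimax et solutions faibles d'\'equations aux d\'eriv\'ees partielles}.
\newblock Th\`ese de doctorat, Universit\'e Paris VII, 1991.

\bibitem[Mit85]{Mit}
S.~A. Mitchell.
\newblock Finite complexes with {$A(n)$}-free cohomology.
\newblock {\em Topology}, 24:227--246, 1985.

\bibitem[Rab86]{Rab}
P.~H. Rabinowitz.
\newblock {\em Minimax Methods in Critical Point Theory with Applications to Differential Equations}.
\newblock CBMS Regional Conference Series in Mathematics 65, Amer. Math. Soc., 1986.

\bibitem[Rav92]{Rav}
D.~C. Ravenel.
\newblock {\em Nilpotence and Periodicity in Stable Homotopy Theory}.
\newblock Annals of Mathematics Studies 128, Princeton University Press, 1992.

\bibitem[Roo18]{Roos}
V.~Roos.
\newblock Non-existence of global characteristics for viscosity solutions.
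\newblock arXiv:1807.01038, 2018.

\bibitem[Roo19]{Roos19}
V.~Roos.
\newblock Variational and viscosity operators for the evolutionary {H}amilton--{J}acobi equation.
\newblock {\em Commun. Contemp. Math.}, 21, 2019.

\bibitem[Str88]{Str}
V.~Strassen.
\newblock The asymptotic spectrum of tensors.
\newblock {\em J. Reine Angew. Math.}, 384:102--152, 1988.

\bibitem[Vit92]{Vit92}
C.~Viterbo.
\newblock Symplectic topology as the geometry of generating functions.
\newblock {\em Math. Ann.}, 292:685--710, 1992.

\bibitem[Vit96]{Vit96}
C.~Viterbo.
\newblock Solutions of {H}amilton--{J}acobi equations and symplectic geometry.
\newblock In {\em S\'eminaire sur les \'Equations aux D\'eriv\'ees Partielles, 1995--1996}. \'Ecole Polytechnique, Palaiseau, 1996.

\bibitem[Vit21]{Vit21}
C.~Viterbo.
\newblock Stochastic homogenization for variational solutions of {H}amilton--{J}acobi equations.
\newblock arXiv:2105.04445, 2021.

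\bibitem[Wei13]{Wei}
Q.~Wei.
\newblock Subtleties of the minmax selector.
\newblock {\em Enseign. Math.}, 59:209--224, 2013.

\end{thebibliography}

\end{document}
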